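\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\CFL}{\mathit{CFL}}
\newcommand{\GC}{\mathit{GC}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{Steenrod squares constrain the geography of link Floer complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the link Floer complex over $\F_2[U,V]$ of every link in $S^3$ is invariant under the change of variables $U\mapsto U+U^2V$. In other words, it carries chain level operations that obey the Cartan formula of the Steenrod squares. In particular, $U^2V\Phi$ is always null-homotopic. This relation passes to direct summands, and it does not follow from the formal properties of knot Floer complexes. We deduce that the knot concordance group does not surject onto the local equivalence group of knot Floer-like complexes, or onto its involutive refinement. Neither cokernel is finitely generated.
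\end{abstract}

\maketitle

\section{Introduction}

Let $\F=\F_2$. Link Floer homology \cite{OS04,Ras03,OS08} assigns to an oriented link $L\subset S^3$ a bigraded free chain complex $\CFL(L)$ over $\F[U,V]$. The geography problem asks which complexes occur. Modulo $UV$, the algebraic possibilities have been classified. Dai, Hom, Stoffregen, and Truong split off a standard complex \cite{DHST21}, and Popovi\'c decomposed the whole complex into snake complexes and local systems \cite{Pop23a}; see also \cite{Han23}. Popovi\'c calls a complex over $\F[U,V]$ \emph{knot Floer-like} if it has the gradings, symmetry, and homology of the complex of a knot. He discovered that such a complex can be \emph{essentially infinite}, meaning that its picture in the plane does not break into finite pieces in any basis. He knew of no algebraic property of knots that restricts this behavior.

Several restrictions on knot Floer complexes are known \cite{HW18,BVV18,Sat19,Top26}. They refer to the top Alexander grading, which can change when an acyclic summand is added. For the study of concordance, the relevant object is the complex up to acyclic summands, that is, its local equivalence class \cite{Hom17}. To our knowledge, no obstruction to realizing a knot Floer-like complex over $\F[U,V]$ in this weaker sense was known; compare \cite{DHST21,Sat19,Pop23b}. We provide one.

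\begin{theorem}\label{thm:main}
Let $L\subset S^3$ be an oriented link and let $C=\CFL(L)$. There are $\F$-linear chain maps $S_k\colon C\to C$ of bidegree $(-2k,-2k)$, with $S_0=\id$, such that for all $k\geq 1$
\begin{equation}\label{eq:cartan}
S_kV=VS_k \qquad\text{and}\qquad S_kU=US_k+U^2VS_{k-1}.
\end{equation}
\end{theorem}

Thus $S=\sum S_k$ is an automorphism of the completed complex that covers the substitution $U\mapsto U+U^2V$. Its first order term has a simple meaning. Let $\Phi$ be the basepoint action, obtained by differentiating the matrix of $\partial$ with respect to $U$.

\begin{corollary}\label{cor:phi}
The map $U^2V\Phi$ is null-homotopic on $\CFL(L)$ and on each of its direct summands.
\end{corollary}

This is a restriction on essentially infinite complexes. It says nothing modulo $UV$, but over $\F[U,V]$ it is far from automatic.

\begin{theorem}\label{thm:W}
For every $k\geq1$ there is a knot Floer-like complex $W_k$ of rank $25$ such that $(UV)^kU\Phi$ is not null-homotopic on any complex locally equivalent to $W_k$. In particular, $W_k$ is not locally equivalent to the complex of any knot in $S^3$. For odd $k$, the complex $W_k$ admits an involution making it an $\iota_K$-complex.
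\end{theorem}

Let $\mathcal C$ be the smooth concordance group. Let $\mathfrak C$ be the group of local equivalence classes of knot Floer-like complexes, which in the language of filtered complexes is Sato's formal knot concordance group \cite{Sat19}. Let $\mathfrak I_K$ be Zemke's group of local equivalence classes of $\iota_K$-complexes \cite{Zem19}.

\begin{theorem}\label{thm:cokernel}
The homomorphisms $\mathcal C\to\mathfrak C$ and $\mathcal C\to\mathfrak I_K$ are not surjective. Their cokernels are not finitely generated.
\end{theorem}

The higher operations give a restriction that can be read off a picture of the complex (Theorem \ref{thm:loops}): a loop of sufficiently isolated arrows must close up in the plane.

To prove Theorem \ref{thm:main}, we consider the Tate complex of the involution on $C\otimes_\F C$. It is a deformation of $C$, and we compute it in two ways. For every complex over $\F[U,V]$ the deformation is trivial, for reasons that depend on there being only two variables. For a grid complex it is a change of variables, because it is defined over the algebra of positive domains, where there is almost no room to deform. Comparing the answers gives the theorem.

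\subsection*{Organization}
Section \ref{sec:background} fixes conventions. Section \ref{sec:diagonals} constructs the deformation and shows that it is trivial over $\F[U,V]$. Section \ref{sec:grid} computes it for grid diagrams and proves Theorem \ref{thm:main}. Section \ref{sec:applications} contains the applications. Section \ref{sec:homotopy} explains the relationship with Floer homotopy theory and what remains open. The complexes $W_k$ are constructed in Section \ref{sec:examples}.

\section{Background on link Floer complexes}\label{sec:background}

\subsection{Complexes}
Let $R=\F[U,V]$ and $Z=UV$. A \emph{complex} over $R$ is finitely generated, free, and bigraded by $\gr=(\gr_U,\gr_V)$, with $\gr(U)=(-2,0)$, $\gr(V)=(0,-2)$, and $\gr(\partial)=(-1,-1)$. We assume $\gr_U\equiv\gr_V \pmod 2$, which holds for links after an overall shift. The \emph{degree} of a homogeneous element is $|x|=\frac12(\gr_U(x)+\gr_V(x))$, so $U$, $V$, and $\partial$ all lower degree by one. A hat denotes completion: we allow infinite sums of terms whose degrees tend to $-\infty$.

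In a homogeneous basis, the nonzero entries of $\partial$ are monomials, and we call them \emph{arrows}. Differentiating them with respect to $U$ and $V$ gives chain maps $\Phi$ and $\Psi$. Differentiating the equation $f\partial=\partial f$ shows that every chain map $f$ over $R$ commutes with $\Phi$ up to homotopy.

\begin{definition}
A \emph{Steenrod structure} on a complex is a sequence of maps $S_k$ as in Theorem \ref{thm:main}.
\end{definition}

\begin{example}\label{ex:finite}
Suppose there are integers $u(x)$ such that every arrow $x\to y$ has $U$-exponent $u(x)-u(y)$. This happens when the picture of the complex breaks into finite pieces. Then $S(U^aV^bx)=(1+Z)^{a+u(x)}U^aV^bx$ defines a Steenrod structure.
\end{example}

The following power series appears throughout:
\[
\kappa(t)=\sum_{j\geq0}t^{2^j-1}=1+t+t^3+t^7+\cdots,\qquad \kappa=1+t\kappa^2.
\]
Let $\partial^\kappa$ be obtained from the matrix of $\partial$ by substituting $U\kappa(Z)$ for $U$.

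\begin{lemma}\label{lem:formal}
Let $C$ be a complex over $R$.
\begin{enumerate}
\item If $C$ has a Steenrod structure, so do its direct summands and all complexes homotopy equivalent to it.
\item If $C$ has a Steenrod structure, then $U^2V\Phi\simeq0$.
\item Suppose $f\colon C\to\widehat C$ is $R$-linear, is the sum of the identity and terms that lower degree, and satisfies $f\partial=\partial^\kappa f$. Then $C$ has a Steenrod structure.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a summand with inclusion $i$ and projection $p$, use $pS_ki$. Every complex is the direct sum of one with $\partial\equiv0$ modulo $(U,V)$ and copies of $R\xrightarrow{1}R$. The first summand is determined up to isomorphism by the homotopy type, by Nakayama's lemma (compare \cite{Pop23a}). The others have Steenrod structures by Example \ref{ex:finite}.

(2) Let $d/dU$ act on coefficients in a basis. By \eqref{eq:cartan}, the map $H=S_1+U^2V\,d/dU$ is $R$-linear, and $\partial H+H\partial=U^2V\Phi$.

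(3) Both $\partial$ and $\partial^\kappa$ have components only in bidegrees $(-2k-1,-2k-1)$. We may therefore discard all components of $f$ except those of bidegrees $(-2k,-2k)$. Let $\psi$ be the substitution $U\mapsto U(1+Z)$, $V\mapsto V$, acting on coefficients. It is inverse to $U\mapsto U\kappa(Z)$ because $\kappa+t\kappa^2=1$. Hence $\psi\partial^\kappa=\partial\psi$, and $S=\psi f$ commutes with $\partial$. Its homogeneous components satisfy \eqref{eq:cartan}.
\end{proof}

\subsection{Grid diagrams}
We refer to \cite{MOS09,OSS15} for grid diagrams. Fix one of size $n\geq2$ for a link $L$ with $l$ components. All rectangles are empty, and the initial state occupies their lower left and upper right corners. The grid complex $\GC$ is freely generated over $R$ by the states, with
\[
\partial x=\sum_{r\colon x\to y}U^{O(r)}V^{X(r)}y,
\]
where $O(r)$ and $X(r)$ count markings. We use the following standard facts.

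\begin{enumerate}
\item[(G1)] $\GC$ is homotopy equivalent to a direct sum of $2^{n-l}$ shifted copies of $\CFL(L)$ \cite{MOS09,OS08,Zem17}. Setting $U=V=1$ gives a complex with nonzero homology.
\item[(G2)] Two domains with the same endpoints differ by an integer combination of rows and columns.
\item[(G3)] A positive domain $D$ is a composite of $\mu(D)$ rectangles, where $\mu$ is the Maslov index. Rows and columns have one decomposition into two rectangles, and all other positive domains of index two have two \cite[Section 2.1]{MS21}.
\end{enumerate}

In \cite{MS21}, (G3) is stated for domains that vanish on some square. The general case follows by subtracting copies of the whole torus.

\section{Diagonals}\label{sec:diagonals}

\subsection{The Tate complex}
\begin{definition}
A \emph{based algebra} is a graded $\F$-algebra $\mathcal A=\bigoplus_{k\geq0}\mathcal A_k$ with finite dimensional pieces and a homogeneous basis, whose elements we call \emph{monomials}. We require that a product of two monomials is a monomial or zero, and that the monomials in $\mathcal A_0$ are orthogonal idempotents with sum $1$. Elements of $\mathcal A_k$ have \emph{length} $k$.

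A \emph{based module} is a finite direct sum of left modules $\mathcal Ae$, where each \emph{generator} $e$ is one of these idempotents placed in some integer degree. Multiplication by $\mathcal A_k$ lowers degree by $k$. A \emph{based complex} is a based module with an $\mathcal A$-linear differential of degree $-1$.
\end{definition}

A based module has an evident $\F$-basis of monomials. A complex over $R$ with a chosen basis is a based complex.

Let $(C,\partial)$ be a based complex. Let $T(C)$ be the completion of $C\otimes_\F C$, and let each monomial $a\in\mathcal A$ act on it by $a\otimes a$. (This action need not be unital.) If $\tau$ exchanges the two factors, then
\[
\delta=\partial\otimes1+1\otimes\partial+1+\tau
\]
is $\mathcal A$-linear and $\delta^2=0$. Define the $\mathcal A$-linear map $\Delta_0\colon C\to T(C)$ by $\Delta_0(y)=y\otimes y$ on monomials. Since $\tau$ permutes the basis of $C\otimes C$,
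\begin{equation}\label{eq:tate}
\ker(1+\tau)=\im\Delta_0\oplus\im(1+\tau),\qquad v\otimes v\equiv\Delta_0(v) \bmod \im(1+\tau)
\end{equation}
in $C\otimes C$, for all $v\in C$.

Let $P$ be a based module. A map $P\to\widehat C$ has \emph{order} $k$ if it lowers degree by $k$. A map $P\to T(C)$ has order $k$ if it takes degree $j$ to degree $2j-k$. Unless we say otherwise, such maps are $\mathcal A$-linear and are possibly infinite sums of components of order $k\geq0$, indicated by subscripts. They extend to $\widehat P$. A \emph{deformed differential} on $P$ is a map $m\colon P\to\widehat P$ with $m_0=0$ and $m^2=0$.

\begin{definition}
A \emph{diagonal} for $(C,\partial)$ is a pair $(m,\Delta)$, where $m$ is a deformed differential on $C$ with $m_1=\partial$, and $\Delta=\Delta_0+\Delta_1+\cdots\colon C\to T(C)$ satisfies $\delta\Delta=\Delta m$.
\end{definition}

If $u\colon C\to\widehat C$ has $u_0=\id$, then $(u^{-1}mu,\Delta u)$ is another diagonal.

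\begin{lemma}\label{lem:existence}
Every based complex has a diagonal.
\end{lemma}

\begin{proof}
Start with $m=\partial$ and $\Delta=\Delta_0+\Delta_1$, where $\Delta_1(x)=\partial x\otimes x$ on generators. We correct $m$ and $\Delta$ order by order to kill $E=\delta\Delta+\Delta m$. Initially $E_0=E_1=0$, and $E_2(x)=\partial x\otimes\partial x+\Delta_0(\partial x)$ lies in $\im(1+\tau)$.

Suppose that $E$ vanishes in orders less than $k$. We have
\[
\delta E+Em=\Delta m^2 .
\]
The left side vanishes in orders less than $k$ and equals $(1+\tau)E_k$ in order $k$. If $m^2\neq0$ and its lowest component has order $j$, then the lowest component of the right side is $\Delta_0(m^2)_j$. This has order $2j$ and does not take values in $\im(1+\tau)$. So $2j>k$, and $(1+\tau)E_k=0$.

Applying \eqref{eq:tate} on generators, we write $E_k=(1+\tau)\Delta'+\Delta_0m'$. Here $\Delta'$ has order $k$ and $m'$ has order $k/2$, with $m'=0$ if $k$ is odd or $k=2$. Adding $\Delta'$ to $\Delta$ and $m'$ to $m$ kills $E_k$ and does not affect lower orders. In the limit $E=0$. Then $\Delta m^2=0$, so $m^2=0$.
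\end{proof}

\begin{lemma}\label{lem:lifting}
Let $(m,\Delta)$ be a diagonal for $C$, let $m'$ be a deformed differential on $P$, and let $\Gamma\colon P\to T(C)$ satisfy $\delta\Gamma=\Gamma m'$. Then there is $f\colon P\to\widehat C$ with $mf=fm'$ and $\Delta_0f_0\equiv\Gamma_0$ modulo $\im(1+\tau)$.
\end{lemma}

\begin{proof}
For maps $f\colon P\to\widehat C$ and $K\colon P\to T(C)$, put $E=\Gamma+\Delta f+\delta K+Km'$. Then
\[
\delta E+Em'=\Delta(mf+fm').
\]
Start with $f=0$ and $K=0$. If $E$ vanishes in orders less than $k$, the previous argument gives $(1+\tau)E_k=0$, and we can kill $E_k$ by changing $K_k$ and $f_{k/2}$. In the limit $E=0$, so $mf=fm'$. The equation $E_0=0$ gives the last assertion.
\end{proof}

\subsection{Complexes in two variables}
\begin{proposition}\label{prop:trivial}
Let $C$ be a complex over $R$ with a chosen basis, and let $(m,\Delta)$ be a diagonal for it. There is an $R$-linear map $f\colon C\to\widehat C$ with $f_0=\id$ and $f\partial=mf$.
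\end{proposition}

\begin{proof}
By Lemma \ref{lem:lifting} and \eqref{eq:tate}, it suffices to find an $R$-linear $\Gamma\colon C\to T(C)$ with $\delta\Gamma=\Gamma\partial$ and $\Gamma_0(v)\equiv v\otimes v$ modulo $\im(1+\tau)$.

First forget the action of $V$. Since $U$ preserves $\gr_V$, we can regard $C$ as a complex of finitely generated graded free $\F[U]$-modules, with homological grading $\gr_V$. It is therefore a direct sum of complexes of the forms
\[
\F[U]x \ \text{ with } \partial x=0,\qquad\qquad \F[U]x\oplus\F[U]y \ \text{ with } \partial x=U^ay,
\]
where $x$ and $y$ are homogeneous. Let $\mathcal B$ be the $\F$-basis of $C$ consisting of the elements $U^ix$ and $U^iy$. Set
\[
\Gamma'(v)=v\otimes v+\partial v\otimes v\qquad(v\in\mathcal B).
\]
This is $\F[U]$-linear. Since $\partial$ maps $\mathcal B$ to $\mathcal B\cup\{0\}$, we have $\delta\Gamma'(v)=\partial v\otimes\partial v=\Gamma'(\partial v)$.

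Write multiplication by $V$ as the sum of its components $V_\alpha$ between pairs of summands, and order the indices. Each $V_\alpha$ is an $\F[U]$-linear chain map, and only finitely many are nonzero on a given element. A summand has dimension at most one in each bidegree, so $V_\alpha$ maps $\mathcal B$ to $\mathcal B\cup\{0\}$. It follows that $(V_\alpha\otimes V_\alpha)\Gamma'=\Gamma'V_\alpha$. The commutator of $\delta$ with $(V_\alpha\otimes V_\beta)\tau$ is $V_\alpha\otimes V_\beta+V_\beta\otimes V_\alpha$. Hence
\[
(V\otimes V)\Gamma'+\Gamma'V=\delta K+K\partial,\qquad\text{where } K=\sum_{\alpha<\beta}(V_\alpha\otimes V_\beta)\tau\Gamma'.
\]

Since $C$ is free over $R$, there is an $\F[U]$-linear map $K'$ that vanishes on the chosen $R$-basis and satisfies $K'V=(V\otimes V)K'+K$. The terms of $K(v)$ have degree at most $2|Vv|$, so by induction $K'$ has components of order $\geq0$. Now $\Gamma=\Gamma'+\delta K'+K'\partial$ commutes with $V$, and so is $R$-linear. It satisfies $\delta\Gamma=\Gamma\partial$ and $\Gamma_0=\Gamma'_0+(1+\tau)K'_0$. Finally, $\Gamma_0'(v)\equiv v\otimes v$ for all $v$, because $v\otimes v$ is additive in $v$ modulo $\im(1+\tau)$.
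\end{proof}

\subsection{A complex of rank one}
Let $Q=\F[h,w]/(h^2+w^2)$, with monomials $w^k$ and $hw^k$, and put $\epsilon=h+w$. Then $\epsilon^2=0$, so $(Q,\epsilon)$ is a based complex over $Q$. Its deformation is not trivial.

\begin{lemma}\label{lem:rankone}
The complex $(Q,\epsilon)$ has a diagonal with $m=\epsilon\kappa(w)$.
\end{lemma}

\begin{proof}
Use subscripts $1,2$ for the factors of $Q\otimes Q$. Put $k=\kappa(w_1w_2)$, $a=1+kw_2$, and $a'=1+kw_1$. The element $\epsilon\kappa(w)$ acts on $T(Q)$ by
\[
(h_1h_2+w_1w_2)k=(\epsilon_1w_2+\epsilon_2w_1+\epsilon_1\epsilon_2)k.
\]
So the equation $\delta\Delta=\Delta m$ reads $\tau\Delta(1)=u\Delta(1)$, where $u=1+\epsilon_1a+\epsilon_2a'+\epsilon_1\epsilon_2k$. Take $\Delta(1)=1+\epsilon_1a+\epsilon_1\epsilon_2kw_1$. From $k=1+w_1w_2k^2$ we get $k+aa'=k(w_1+w_2)$. Therefore
\[
u\Delta(1)=1+\epsilon_2a'+\epsilon_1\epsilon_2(k+aa'+kw_1)=1+\epsilon_2a'+\epsilon_1\epsilon_2kw_2=\tau\Delta(1).\qedhere
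\]
\end{proof}

\section{Deforming the grid complex}\label{sec:grid}

\subsection{The algebra of positive domains}
Let $\Lambda$ be the $\F$-vector space spanned by the positive domains of the grid, each recorded together with its initial and final state. The product $DD'$ is the concatenation if $D'$ starts where $D$ ends, and is zero otherwise. By (G3), this is a based algebra with length $\mu$.

Let $A_i\in\Lambda$ be the $i$th row, summed over all states, and let $B_j$ be the $j$th column. These elements are central. Writing $\partial\in\Lambda$ for the sum of all rectangles, (G3) gives
\begin{equation}\label{eq:curvature}
\partial^2=\sum_iA_i+\sum_jB_j.
\end{equation}
So the commutator $[\partial,\cdot\,]$ is a differential on $\Lambda$. The dual complex was introduced by Manolescu and Sarkar with one square removed \cite{MS21}, and its homology for the full grid was computed by Tao \cite{Tao24}. We include a proof of the form we need. It is a variation on the filtration argument of \cite[Proposition 3.4]{MS21}.

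\begin{lemma}\label{lem:rigid}
Every cocycle in $(\Lambda,[\partial,\cdot\,])$ is cohomologous to a polynomial in the $A_i$ and $B_j$. A polynomial is a coboundary if and only if it lies in the ideal generated by the elements $A_i+B_j$.
\end{lemma}

\begin{proof}
Multiplying each domain by its multiplicity at a fixed square is a derivation of $\Lambda$. Applying it to \eqref{eq:curvature} shows that $A_i+B_j$ is a coboundary. So it suffices to show that the powers of the top row $A$ form a basis of the cohomology.

Number the circles, rows, and columns from $0$ to $n-1$, so that column $i$ lies between the vertical circles $i$ and $i+1$, and similarly for rows. Column indices are taken modulo $n$. Let $x_i$ be the height of the state $x$ on the vertical circle $i$. For a domain $D$ from $x$ to $y$, let $D(i,j)$ be its multiplicity in column $i$ and row $j$, and put $t_i=D(i,n-1)$. Then
\[
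D(i,j)-D(i-1,j)=t_i-t_{i-1}+[j\geq x_i]-[j\geq y_i],
\]
where a bracket is $1$ if its condition holds and $0$ otherwise. Indeed, this holds for rectangles and is additive.

Call a rectangle \emph{$i$-thin} if it lies in column $i$ and avoids the top row. One such rectangle starts at $x$ if $x_i<x_{i+1}$, and one ends at $x$ if $x_i>x_{i+1}$. In the first case it covers the rows $x_i\leq j<x_{i+1}$. For these $j$ and positive $D$, the formula gives
\begin{equation}\label{eq:ineq}
D(i,j)\geq t_i-t_{i-1}+[j<y_i],\qquad D(i,j)\geq t_i-t_{i+1}+[j\geq y_{i+1}].
\end{equation}

We will pass to graded pieces in which the differential only uses rectangles that avoid the top row. Such a piece is acyclic if, for some $i$, each of its domains with $x_i<x_{i+1}$ contains the $i$-thin rectangle starting at $x$. To see this, filter it by the total multiplicity outside column $i$, and filter the result by $[y_i>y_{i+1}]$. What remains of the differential is left multiplication by $i$-thin rectangles. This is a bijection from the domains with $x_i>x_{i+1}$ to those with $x_i<x_{i+1}$. All filtrations here are finite in each length.

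First filter $\Lambda$ by $\sum t_i$. The associated graded complex splits into pieces $\Lambda^t$ indexed by the vector $t$. If $t$ is not constant, then $t_i>t_{i-1}$ for some $i$, and $\Lambda^t$ is acyclic by \eqref{eq:ineq}. If all $t_i$ equal $k$, multiplication by $A^k$ identifies $\Lambda^0$ with $\Lambda^t$.

Next filter $\Lambda^0$ by the total multiplicity in the last column. The graded pieces are indexed by the vector $u$ of multiplicities in that column, and $u_{n-1}=0$. If $u\neq0$, then $u_j>u_{j-1}$ for some $j\neq n-1$. The same argument, reflected in the diagonal, shows that this piece is acyclic.

We are left with domains avoiding the top row and the last column. A rectangle of this kind increases the number of inversions of a state. Filter by the number of inversions of $y$, which gives one piece for each $y$. If $y_i>y_{i+1}$ for some $i\leq n-2$, then for each relevant $j$ one of the inequalities \eqref{eq:ineq} gives $D(i,j)\geq1$, so the piece is acyclic. If $y$ has no inversions, the piece consists of a single constant domain.

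Thus the cohomology of $\Lambda^0$ is one-dimensional and lies in length zero, so it is spanned by $1$. The inclusion $\F[A]\to\Lambda$ is then a quasi-isomorphism on associated graded complexes, and hence a quasi-isomorphism.
\end{proof}

\subsection{A normal form}
To obtain an honest complex from \eqref{eq:curvature}, we adjoin square roots. This is a familiar device from the theory of matrix factorizations \cite{Kno87}. Let $\Lambda'$ be obtained from $\Lambda$ by adjoining central elements $a_i,b_j$ of length one with $a_i^2=A_i$ and $b_j^2=B_j$. It is a based algebra, whose monomials are the products of a domain with a squarefree monomial in the $a_i,b_j$. The element
\[
d=\partial+\sum_ia_i+\sum_jb_j
\]
satisfies $d^2=0$. Right multiplication by $d$ makes $\Lambda'$ a based complex over itself, with one generator for each state. We identify its endomorphisms with elements of $\widehat{\Lambda'}$.

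Since $[d,\cdot\,]=[\partial,\cdot\,]$, the complex $(\Lambda',[d,\cdot\,])$ is a direct sum of copies of $\Lambda$. By Lemma \ref{lem:rigid}, every cocycle in it is cohomologous to a polynomial in the $a_i,b_j$.

We write $\F[[A,B]]\subset\F[[a,b]]$ for the power series rings in these $2n$ variables. A \emph{weight system} $c$ assigns to each square $s$ a series $c_s\in\F[[A,B]]$ with constant term $1$. Let $i(s)$ and $j(s)$ be the row and column of $s$. Put
\[
c^D=\prod_sc_s^{D(s)},\qquad \partial_c=\sum_rc^r\,r,\qquad \alpha_i=\prod_{i(s)=i}c_s,\qquad \beta_j=\prod_{j(s)=j}c_s .
\]
Since $c^D$ is central and multiplicative in $D$, equation \eqref{eq:curvature} gives
\[
\partial_c^2=\Omega_c,\qquad\text{where }\Omega_c=\sum_i\alpha_iA_i+\sum_j\beta_jB_j.
\]

\begin{lemma}\label{lem:normal}
The complex $(\Lambda',d)$ has a diagonal with $m=\partial_c+g$, where $c$ is a weight system, $g\in\F[[a,b]]$, and $g^2=\Omega_c$ in $\F[[A,B]]$.
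\end{lemma}

\begin{proof}
Take any diagonal. We arrange by induction on $k\geq2$ that $m$ and $\partial_c+g$ agree in lengths less than $k$, and that $\Omega_c+g^2$ has no terms of length at most $k$. For $k=2$, take $c_s=1$ and $g=\sum a_i+\sum b_j$.

Let $e$ be the length $k$ part of $m+\partial_c+g$, and let $z$ be the length $k+1$ part of $\Omega_c+g^2$. The length $k+1$ part of $m^2=0$ reads $z=[d,e]$. By Lemma \ref{lem:rigid},
\[
z=\sum_sq_s\,(A_{i(s)}+B_{j(s)})
\]
for polynomials $q_s$ in $A,B$ of length $k-1$. Replace $c_s$ by $c_s(1+q_s)$. This does not change $\partial_c$ in lengths less than $k$, and it changes $\Omega_c$ by $z$ and longer terms. So we may assume $z=0$.

Now $e$ is a cocycle, so $e=p+[d,v]$, with $p$ a polynomial in $a,b$ of length $k$ and $v$ of length $k-1$. Add $p$ to $g$ and conjugate $m$ by $1+v$. This kills $e$, and it changes $g^2$ only in length $2k>k+1$. The induction is complete, and the corrections converge.
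\end{proof}

\subsection{Specializing}
Let $\mathcal A$ be a commutative based algebra in which $1$ is a monomial. Let $\chi$ send monomials of $\Lambda'$ to monomials of $\mathcal A$, with $\chi(\lambda\lambda')=\chi(\lambda)\chi(\lambda')$ whenever $\lambda\lambda'\neq0$. Let $C_\chi$ be the free $\mathcal A$-module on the states. Define $\sigma\colon\Lambda'\to C_\chi$ by $\sigma(\lambda)=\chi(\lambda)y$ for a monomial $\lambda$ from $x$ to $y$. Suppose the states are graded so that $|x|-|\sigma(\lambda)|$ is always the length of $\lambda$.

Write $e_x$ for the constant domain at $x$. The formula $x\mapsto\sigma(e_xd)$ makes $C_\chi$ a based complex. A diagonal $(m,\Delta)$ for $\Lambda'$ induces one for $C_\chi$, given by
\[
m_\chi(x)=\sigma(e_xm),\qquad \Delta_\chi(x)=(\sigma\otimes\sigma)\Delta(e_x).
\]
Indeed, $\sigma$ takes monomials to monomials, so $\Delta_\chi\sigma=(\sigma\otimes\sigma)\Delta$, and the defining equation is carried along.

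We specialize twice. The first specialization determines the coefficients in Lemma \ref{lem:normal}. A bar denotes the result of setting all $A_i$ and $B_j$ equal to a single variable $t$.

\begin{lemma}\label{lem:calibrate}
In Lemma \ref{lem:normal}, $\bar\alpha_i=\bar\beta_j=\kappa(t)$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
Choose one of the $2n$ variables $a_i,b_j$, and let $g'(w)$ be the corresponding partial derivative of $g$, evaluated with all variables equal to $w$. We first show that $g'=\kappa$.

Specialize to $Q$, sending a domain $D$ to $w^{\mu(D)}$, the chosen variable to $h=w+\epsilon$, and the other variables to $w$. All states have degree zero. The differential of $C_\chi$ is $wJ+\epsilon$, where $J$ is the differential of $\GC$ at $U=V=1$. Moreover
\[
m_\chi=M+\epsilon g'(w)
\]
for a matrix $M$ over $\F[[w]]$.

By (G1), there are a cycle $z$ and a cocycle $\zeta$ for $J$ with $\zeta(z)=1$. They define chain maps $\iota\colon(Q,\epsilon)\to C_\chi$ and $\pi\colon C_\chi\to(Q,\epsilon)$. Let $\Delta_Q$ be the map from Lemma \ref{lem:rankone}. Applying Lemma \ref{lem:lifting} to $(\iota\otimes\iota)\Delta_Q$ and to $(\pi\otimes\pi)\Delta_\chi$ gives a vector $v+\epsilon v'$ and a covector $\eta+\epsilon\eta'$ with
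\[
m_\chi(v+\epsilon v')=\epsilon\kappa(w)v,\qquad(\eta+\epsilon\eta')m_\chi=\epsilon\kappa(w)\eta .
\]
Here $v,v',\eta,\eta'$ have entries in $\F[[w]]$, and $v\equiv z$ and $\eta\equiv\zeta$ modulo $w$. The first equation gives $Mv'=(g'+\kappa)v$ and the second gives $\eta M=0$. So $(g'+\kappa)\eta(v)=0$. Since $\eta(v)$ is a unit, $g'=\kappa$.

Over $\F_2$, the series $\Omega_c=g^2$ is obtained from $g$ by replacing $a_i,b_j$ by $A_i,B_j$. So each partial derivative of $\Omega_c$ becomes $\kappa(t)$ after applying the bar. On the other hand,
\[
\frac{\partial\Omega_c}{\partial A_k}=\alpha_k+\sum_s\bigl(\alpha_{i(s)}A_{i(s)}+\beta_{j(s)}B_{j(s)}\bigr)\,c_s^{-1}\frac{\partial c_s}{\partial A_k},
\]
and similarly for $B_k$. Thus each $\bar\alpha_k+\kappa$ and each $\bar\beta_k+\kappa$ lies in the ideal generated by the elements $t(\bar\alpha_i+\bar\beta_j)$. If all $\bar\alpha_i$ and $\bar\beta_j$ agree with $\kappa$ modulo $t^N$, they therefore agree with it modulo $t^{N+1}$. The lemma follows by induction.
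\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:phi}]
Specialize the diagonal of Lemma \ref{lem:normal} to
\[
R'=R[w]/(w^2+UV),\qquad\gr(w)=(-1,-1),
\]
by sending a domain $D$ to $U^{O(D)}V^{X(D)}$ and all $a_i,b_j$ to $w$. This is multiplicative because each row and each column contains one $O$ and one $X$. Since $\sum a_i+\sum b_j$ maps to $2nw=0$, we have $C_\chi=\GC\otimes_RR'$.

By Lemma \ref{lem:calibrate}, $g(w,\dots,w)^2=2nw^2\kappa(w^2)=0$, so $g(w,\dots,w)=0$. Taking $t=Z$, we obtain
\[
m_\chi(x)=\sum_{r\colon x\to y}\bar c^{\,r}\,U^{O(r)}V^{X(r)}y .
\]
Divide $\bar c_s$ by $\kappa(Z)$ at the squares marked $O$, and call the resulting weights $c'_s$. Their product along every row and column is $1$. By (G2), $(c')^D$ depends only on the endpoints $x,y$ of $D$. It therefore equals $\nu_y/\nu_x$ for some series $\nu_x\in1+Z\F[[Z]]$. After conjugating by the diagonal matrix $(\nu_x)$, we have a diagonal for $C_\chi$ with
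\[
m_\chi(x)=\sum_{r\colon x\to y}\bigl(U\kappa(Z)\bigr)^{O(r)}V^{X(r)}y=\partial^\kappa x .
\]

Now restrict scalars to $R$. Then $C_\chi=\GC\oplus w\,\GC$ is a complex over $R$ with the same monomials, so this is still a diagonal. Proposition \ref{prop:trivial} gives an $R$-linear map $f$ with $f_0=\id$ and $f\partial=\partial^\kappa f$. By Lemma \ref{lem:formal}(3), $C_\chi$ has a Steenrod structure. By Lemma \ref{lem:formal}(1) and (G1), so do $\GC$, $\CFL(L)$, and every summand of $\CFL(L)$. The corollary follows from Lemma \ref{lem:formal}(2).
\end{proof}

\section{Topological applications}\label{sec:applications}

\subsection{Loops of arrows}
Fix a homogeneous basis of a complex $C$. For an $R$-linear map $F$, write $F_{xy}$ for the coefficient of $y$ in $F(x)$.

\begin{definition}
An arrow $x\to y$ with monomial $\rho$ is \emph{$k$-isolated} if no other arrow leaving $x$ or entering $y$ has a monomial dividing $Z^k\rho$. The \emph{winding} of a loop of arrows is the sum of their $U$-exponents, with sign $+$ for arrows traversed forwards and $-$ for arrows traversed backwards.
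\end{definition}

The winding measures how far along the diagonal the loop has moved in the usual picture of $C$ when it returns to its initial generator. The following observation is immediate from the definition.

\begin{lemma}\label{lem:isolated}
Let $x\to y$ be a $k$-isolated arrow with monomial $\rho$. Let each entry of $\partial'$ be a multiple of the corresponding entry of $\partial$. For $0\leq j\leq k$, the coefficients of $Z^j\rho$ in $(F\partial')_{xy}$ and $(\partial'F)_{xy}$ equal those in $\partial'_{xy}F_{yy}$ and $F_{xx}\partial'_{xy}$, respectively.
\end{lemma}

\begin{theorem}\label{thm:loops}
In any homogeneous basis of $\CFL(L)$, the winding of a loop of $k$-isolated arrows is divisible by the smallest power of $2$ that exceeds $k$. In particular, if the winding has absolute value at most $k$, then it is zero.
\end{theorem}

\begin{proof}
Let $F$ be the $R$-linear map that agrees with $S=\sum S_j$ on the basis. Then $F\partial'=\partial F$, where $\partial'$ is obtained from $\partial$ by substituting $U(1+Z)$ for $U$. The diagonal entries of $F$ lie in $1+Z\F[[Z]]$. For an arrow $x\to y$ of the loop with $U$-exponent $a$, Lemma \ref{lem:isolated} gives
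\[
(1+Z)^aF_{yy}\equiv F_{xx}\pmod{Z^{k+1}}.
\]
If $\omega$ is the winding, then $(1+Z)^\omega\equiv1$ modulo $Z^{k+1}$. When $\omega$ is an odd multiple of $2^j$, we have $(1+Z)^\omega=1+Z^{2^j}+\cdots$, so $2^j>k$.
\end{proof}

\subsection{Local equivalence}
Following \cite{Pop23a}, a complex $C$ is \emph{knot Floer-like} if it satisfies two conditions. It is homotopy equivalent to the complex obtained by exchanging $U$ with $V$ and $\gr_U$ with $\gr_V$. Moreover, $H_*(C/U)$ modulo torsion is $\F[V]$, generated in $\gr_U=0$. The homology of such a complex becomes free of rank one when $U$ and $V$ are inverted.

A \emph{local map} is a bigrading preserving chain map over $R$ that induces an isomorphism on this localized homology. Two complexes are \emph{locally equivalent} if there are local maps in both directions. The classes form a group $\mathfrak C$ under tensor product, with inverses given by duals, and $K\mapsto[\CFL(K)]$ is a homomorphism on $\mathcal C$ \cite{Hom17,Sat19,Zem19}.

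An \emph{$\iota_K$-complex} is a complex with the same localized homology and a chain map $\iota$ that exchanges the two variables and the two gradings and satisfies $\iota^2\simeq\id+\Phi\Psi$. Requiring local maps to commute with $\iota$ up to homotopy gives the group $\mathfrak I_K$ and a homomorphism $\mathcal C\to\mathfrak I_K$. On underlying complexes, the group operations are again tensor product and dual \cite{Zem19}.

\begin{proof}[Proof of Theorem \ref{thm:cokernel}, given Theorem \ref{thm:W}]
Let $G$ be $\mathfrak C$ or $\mathfrak I_K$. Let $G_k$ be the set of classes having a representative on which $Z^kU\Phi\simeq0$. On a tensor product $\Phi=\Phi\otimes1+1\otimes\Phi$, and on a dual $\Phi$ is transposed. So $G_1\subset G_2\subset\cdots$ are subgroups.

Their union is $G$. Indeed, after inverting $U$ and $V$, the endomorphism complex of any representative has homology $\F[U^{\pm1},V^{\pm1}]$. This vanishes in the bidegree $(-1,-1)$ of $U\Phi$, so some power of $Z$ kills the class of $U\Phi$.

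The image of $\mathcal C$ lies in $G_1$ by Corollary \ref{cor:phi}. If the cokernel were finitely generated, we would have $G=G_k$ for all large $k$. But for odd $k$, the class of $W_k$ lies in $G\setminus G_k$ by Theorem \ref{thm:W}.
\end{proof}

\section{Connection with Floer homotopy theory}\label{sec:homotopy}
Nothing in this section is used in the proofs.

For the chain complex of a space, the diagonal of the space provides a map like $\Delta$, and this is the classical source of the Steenrod squares. Our use of the Tate complex of a tensor square follows Kaledin \cite{Kal08} and Lipshitz and Treumann \cite{LT16}, who applied it to Heegaard Floer homology. It is an algebraic version of the Tate diagonal \cite{NS18}. From this point of view, Proposition \ref{prop:trivial} suggests that every complex over $R$ lifts to a spectrum on which $U$ and $V$ act as maps. Section \ref{sec:grid} suggests that a grid complex also has a lift with a circle action, in which $Z$ is an Euler class and so $\mathrm{Sq}(Z)=Z+Z^2$. The maps $S_k$ compare the two. We construct no spectra, and we do not claim that the $S_k$ are canonical.

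Manolescu and Sarkar construct a spectrum from a grid diagram \cite{MS21}, and Tao describes a second Steenrod square on link Floer homology \cite{Tao25}. The construction of \cite{MS21} forbids domains that pass through one of the markings. This makes $UV$ null-homotopic, so Corollary \ref{cor:phi} is not visible there.

Our argument is specific to characteristic two and to links in $S^3$. We do not know whether every knot Floer-like complex with a Steenrod structure is locally equivalent to the complex of a knot. We also do not decide whether the particular complex $D$ of \cite{Pop23a} is realized.

\section{Examples of knot Floer-like complexes}\label{sec:examples}

\subsection{Example $W_k$}
Fix $k\geq1$, and put $N=k+1$ and $s=6N$. The complex $W_k$ has one generator $z$ and four generators $p_j,l_j,r_j,q_j$ for each $j\in\{1,2,3,4,+,-\}$. Each set of four forms a square:
\[
p_j\mapsto V^sl_j+U^sr_j,\qquad l_j\mapsto U^sq_j,\qquad r_j\mapsto V^sq_j,\qquad q_j\mapsto 0 .
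\]
The differential is the sum of these terms and the following diagonal arrows, shown in Figure \ref{fig:W}:
\begin{gather*}
z\mapsto Z^{4N}q_1+U^NV^{5N}q_++U^{5N}V^Nq_-,\\
p_1\mapsto Z^{5N}q_2,\qquad p_2\mapsto Z^{5N-1}q_3,\qquad p_3\mapsto Z^{4N}q_4,\\
p_+\mapsto U^{5N}V^Nq_4,\qquad p_-\mapsto U^NV^{5N}q_4 .
\end{gather*}

\begin{figure}[t]
\begin{tikzpicture}[sq/.style={draw,thick,minimum size=7mm},every edge/.style={draw,->,thick}]
\node (z) at (0,0) {$z$};
\node[sq] (1) at (2.4,0) {$1$};
\node[sq] (2) at (4.8,0) {$2$};
\node[sq] (3) at (7.2,0) {$3$};
\node[sq] (4) at (9.6,0) {$4$};
\node[sq] (p) at (4.8,2.2) {$+$};
\node[sq] (m) at (4.8,-2.2) {$-$};
\path (z) edge node[above,pos=0.7]{\small$Z^{4N}$} (1)
(1) edge node[above]{\small$Z^{5N}$} (2)
(2) edge node[above]{\small$Z^{5N-1}$} (3)
(3) edge node[above,pos=0.3]{\small$Z^{4N}$} (4)
(z) edge node[above left]{\small$U^NV^{5N}$} (p)
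(p) edge node[above right]{\small$U^{5N}V^N$} (4)
(z) edge node[below left]{\small$U^{5N}V^N$} (m)
(m) edge node[below right]{\small$U^NV^{5N}$} (4);
\end{tikzpicture}
\caption{The complex $W_k$. Each box is a square of side $s$. Arrows leave a square from $p_j$ and enter it at $q_j$.}
\label{fig:W}
\end{figure}

Every diagonal arrow starts at a generator with no incoming arrows and ends at a cycle, so $\partial^2=0$. The bigrading is given by $\gr(z)=\gr(q_4)=(0,0)$,
\begin{gather*}
\gr(q_1)=(8N-1,8N-1),\quad\gr(q_2)=(6N,6N),\quad\gr(q_3)=(4N-1,4N-1),\\
\gr(q_+)=(2N-1,10N-1),\qquad\gr(q_-)=(10N-1,2N-1),
\end{gather*}
and by letting $l_j$, $r_j$, and $p_j$ differ from $q_j$ by $(1-2s,1)$, $(1,1-2s)$, and $(2-2s,2-2s)$, respectively.

Modulo $UV$, the complex is the direct sum of the trivial complex on $z$ and six squares, so it has the homology of a knot. Let $\iota$ exchange $U$ with $V$, the letter $l$ with $r$, and the index $+$ with $-$. It is a chain map with $\iota^2=\id$, so $W_k$ is knot Floer-like. If $k$ is odd, then $N$ is even and $p_2\to q_3$ is the only arrow with an odd exponent. In this case $\Phi\Psi=0$, so $(W_k,\iota)$ is an $\iota_K$-complex.

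\begin{lemma}\label{lem:Wisolated}
Every arrow of $W_k$ is $k$-isolated. The loop
\[
\gamma\colon\ z\to q_1\leftarrow l_1\leftarrow p_1\to q_2\leftarrow l_2\leftarrow p_2\to q_3\leftarrow l_3\leftarrow p_3\to q_4\leftarrow p_+\to l_+\to q_+\leftarrow z
\]
has winding $-1$.
\end{lemma}

\begin{proof}
Consider two arrows with the same source or the same target. Their exponent vectors are two of $(6N,0)$, $(0,6N)$, $(a,b)$ with $N\leq a,b\leq5N$, or else two of $(4N,4N)$, $(N,5N)$, $(5N,N)$. In every case, each of the two exceeds the other by at least $N>k$ in some coordinate. This proves isolation. The forward arrows of $\gamma$ have total $U$-exponent $18N-1+s$, and the backward arrows have total $U$-exponent $6N+3s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
Suppose that $f\colon W_k\to C$ and $g\colon C\to W_k$ are local maps and that $Z^kU\Phi\simeq0$ on $C$. Put $h=gf$. Since $f$ commutes with $\Phi$ up to homotopy, there is an $R$-linear map $H$ on $W_k$ with
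\begin{equation}\label{eq:contradiction}
h\circ Z^kU\Phi=\partial H+H\partial .
\end{equation}

We first show that $h_{xx}=1$ for all $x$ on $\gamma$. After inverting $U$ and $V$, the squares span an acyclic subcomplex, and the homology of $W_k$ is generated by
\[
\xi=z+U^{-s}\bigl(Z^{4N}l_1+U^NV^{5N}l_++U^{5N}V^Nl_-\bigr).
\]
No arrow enters $z$ and $h$ is local, so the coefficient of $z$ in $h(\xi)$ is $1$. The last three terms of $\xi$ can only contribute monomials with positive $V$-exponent. Hence $h_{zz}=1$. Lemma \ref{lem:isolated}, applied to $h\partial=\partial h$, shows that $h_{xx}=h_{yy}$ along every arrow $x\to y$, which proves the claim.

For an $R$-linear map $F$, let $\lambda(F)\in\F$ be the sum, over the arrows $x\to y$ of $\gamma$, of the coefficient of $Z^k\partial_{xy}$ in $F_{xy}$. By Lemma \ref{lem:isolated}, an arrow $x\to y$ contributes to $\lambda(\partial H+H\partial)$ the coefficient of $Z^k$ in $H_{xx}+H_{yy}$. Every generator on $\gamma$ appears twice, so $\lambda(\partial H+H\partial)=0$.

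The entry of $U\Phi$ at an arrow with $U$-exponent $a$ is $a\,\partial_{xy}$. By Lemma \ref{lem:isolated} again, this arrow contributes $a\,h_{yy}=a$ to $\lambda(h\circ Z^kU\Phi)$. The sum of these contributions is the winding of $\gamma$ modulo $2$, which is $1$ by Lemma \ref{lem:Wisolated}. This contradicts \eqref{eq:contradiction}.

The assertion about knots now follows from Corollary \ref{cor:phi}.
\end{proof}

\begin{thebibliography}{DHST21}

\bibitem[BVV18]{BVV18} J.~A. Baldwin and D.~S. Vela-Vick, \emph{A note on the knot Floer homology of fibered knots}, Algebr. Geom. Topol. 18 (2018).

\bibitem[DHST21]{DHST21} I.~Dai, J.~Hom, M.~Stoffregen, and L.~Truong, \emph{More concordance homomorphisms from knot Floer homology}, Geom. Topol. 25 (2021), 275--338.

\bibitem[Han23]{Han23} J.~Hanselman, \emph{Knot Floer homology as immersed curves}, arXiv:2305.16271.

\bibitem[HW18]{HW18} M.~Hedden and L.~Watson, \emph{On the geography and botany of knot Floer homology}, Selecta Math. 24 (2018).

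\bibitem[Hom17]{Hom17} J.~Hom, \emph{A survey on Heegaard Floer homology and concordance}, J. Knot Theory Ramifications 26 (2017).

\bibitem[Kal08]{Kal08} D.~Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. 4 (2008).

\bibitem[Kn\"o87]{Kno87} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem[LT16]{LT16} R.~Lipshitz and D.~Treumann, \emph{Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double covers}, J. Eur. Math. Soc. 18 (2016).

\bibitem[MOS09]{MOS09} C.~Manolescu, P.~Ozsv\'ath, and S.~Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. 169 (2009).

\bibitem[MS21]{MS21} C.~Manolescu and S.~Sarkar, \emph{A knot Floer stable homotopy type}, arXiv:2108.13566.

\bibitem[NS18]{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

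\bibitem[OS04]{OS04} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004), 58--116.

\bibitem[OS08]{OS08} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. 8 (2008), 615--692.

\bibitem[OSS15]{OSS15} P.~Ozsv\'ath, A.~Stipsicz, and Z.~Szab\'o, \emph{Grid homology for knots and links}, American Mathematical Society, 2015.

\bibitem[Pop23a]{Pop23a} D.~Popovi\'c, \emph{Link Floer homology splits into snake complexes and local systems}, arXiv:2306.05546.

\bibitem[Pop23b]{Pop23b} D.~Popovi\'c, \emph{Algebraic realizability of knot Floer-like complexes}, arXiv:2306.04861.

\bibitem[Ras03]{Ras03} J.~Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem[Sat19]{Sat19} K.~Sato, \emph{The $\nu^+$-equivalence classes of genus one knots}, arXiv:1907.09116.

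\bibitem[Tao24]{Tao24} Y.~Tao, \emph{Obstruction complexes in grid homology}, arXiv:2404.19747.

\bibitem[Tao25]{Tao25} Y.~Tao, \emph{A Steenrod square for link Floer homology}, arXiv:2511.02000.

\bibitem[Top26]{Top26} \emph{On the top and next-to-top terms of knot Floer homology}, arXiv:2612.31249.

\bibitem[Zem17]{Zem17} I.~Zemke, \emph{Quasistabilization and basepoint moving maps in link Floer homology}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Zem19]{Zem19} I.~Zemke, \emph{Connected sums and involutive knot Floer homology}, Proc. Lond. Math. Soc. 119 (2019), 214--265.

\end{thebibliography}

\end{document}
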